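\documentclass[final]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\pa{\partial}\def\e{\varepsilon}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cB{\mathcal B}\def\cL{\mathcal L}\def\cE{\mathcal E}
\def\fb{\mathfrak b}\def\fv{\mathfrak v}\def\fc{\mathfrak c}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\par\noindent}

\begin{document}
\begin{frontmatter}
\title{Arbitrary blow up dynamics and failure of soliton resolution for the energy critical Schr\"odinger map problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger maps from the plane to a closed K\"ahler manifold. We prove that any smooth flow on a closed manifold, coupled to any smooth laws for the scale and the center, is the exact modulation system of a family of Schwartz class solutions. The target can be any K\"ahler manifold of large dimension, after a H\"older small change of its metric. For a single metric, every closed connected subset of the plane is the singular set of a solution at its first blow up time, all power like rates between $(T-t)^{1/2+\delta}$ and $(T-t)^{1/\delta}$ occur, and a $C^\infty$ solution can lose all its energy to infinity in finite time. We also construct global solutions which do not radiate and never approach a solitary wave or a breather. Soliton resolution is therefore false for general K\"ahler targets.

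\medskip\noindent{\bf R\'esum\'e}\par\noindent
Tout flot lisse sur une vari\'et\'e compacte gouverne exactement une famille d'applications de Schr\"odinger du plan dans une vari\'et\'e k\"ahl\'erienne convenable. On en d\'eduit des lieux et des vitesses d'explosion tr\`es g\'en\'eraux. On donne aussi un contre-exemple \`a la r\'esolution en solitons.
\end{abstract}
\end{frontmatter}

\section*{Version fran\c{c}aise abr\'eg\'ee}

Pour $\pa_tu=J\tau(u)$ en dimension deux, les solutions explosives connues concentrent une application harmonique en un point. Nous montrons que ce sc\'enario ne s'\'etend pas \`a toutes les cibles k\"ahl\'eriennes. En grande dimension, et apr\`es une petite perturbation h\"old\'erienne de la m\'etrique, la forme, l'\'echelle et le centre d'une bulle peuvent suivre un syst\`eme dynamique prescrit (th\'eor\`eme \ref{main}). Le lieu singulier peut alors \^etre une courbe, le plan entier, ou vide. Le flot horocyclique se r\'ealise par des solutions globales localis\'ees qui n'approchent aucune solution presque p\'eriodique (th\'eor\`eme \ref{compact}).

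\section{Setting of the problem and main results}

Let $(N,J,g)$ be a closed K\"ahler manifold. The subject of this paper is the Schr\"odinger map equation
\begin{equation}\label{SM}
\pa_tu=J\tau(u),\qquad \tau(u)=\sum_{k=1}^2\nabla_k\pa_ku,\qquad x\in\R^2,\quad u(t,x)\in N,
\end{equation}
which reads $\pa_tu=u\wedge\Delta u$ for the round sphere. The energy $E(u)=\frac12\int|\nabla u|_g^2\,dx$ is conserved, and it is invariant under the symmetry $u\mapsto u(\lambda^2t,\lambda x)$. Data which differ from a constant by an $H^\infty$ function generate a unique maximal solution in that class \cite{DW,McG}. This solution is global if the energy is small \cite{BIKT,Li}.

Large solutions have been studied mostly for the sphere and the hyperbolic plane, under equivariant symmetry; see \cite{BIKT2} for scattering results. Merle, Rapha\"el and Rodnianski \cite{MRR0,MRR} constructed the first singularities. Their solutions concentrate one harmonic map at one point, at the speed $\lambda(t)\sim (T-t)/|\log(T-t)|^2$. Further speeds were found in \cite{Per,JXYZ}, and infinite time bubble towers in \cite{Yin}. The sphere also carries traveling and precessing waves below the energy of the harmonic maps \cite{Wei,CH}.

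These results fit a picture which is expected of critical dispersive equations in general.
\begin{itemize}
\item[(a)] Energy concentrates at finitely many points. This holds for the harmonic heat flow into any closed target \cite{Str}. Merle and Rapha\"el conjectured the analogue for the $L^2$ critical Schr\"odinger equation \cite{MR}.
\item[(b)] Smooth data blow up at a few distinguished speeds, as in \cite{MRR,JXYZ}.
\item[(c)] A solution resolves into solitary waves and radiation. For wave maps, every singularity produces a harmonic map, whatever the closed target \cite{ST}, and the full resolution is known for equivariant maps to the sphere \cite{JL}. A weak form of this conjecture asks only that localized solutions which do not radiate be almost periodic in time; see \cite{Sof,Tao1}.
\end{itemize}
We show that all three statements fail for \eqref{SM} with general K\"ahler targets.

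\medskip
Fix a closed K\"ahler manifold $(N,J,g_0)$ of complex dimension $n$, a point $p\in N$ and $\gamma\in(0,1)$. We consider K\"ahler metrics $g$ in the K\"ahler class of $g_0$ which coincide with $g_0$ outside a coordinate ball centered at $p$. The phrase \emph{there is a small perturbation $g$ of $g_0$} means that such a smooth metric exists with both the ball and $\|g-g_0\|_{C^\gamma}$ as small as we wish. Our maps take their values in this ball, and $\cS$ is the Schwartz class in these coordinates. We write $\mathbb S^1=\R/2\pi\mathbb Z$.

\begin{theorem}[Realization of arbitrary modulation equations]\label{main}
Let $X$ be a smooth vector field on a closed manifold $B$ of positive dimension. Let $b\in C^\infty(B;\R)$, $v\in C^\infty(B;\R^2)$ and $n\ge8\dim B+10$. There are a small perturbation $g$ of $g_0$, a constant $\kappa>0$ and a smooth embedding
$Q:\mathbb S^1\times B\times[0,1]\to\cS$
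with the following property. For every solution $(\beta,\lambda,q)$, $\lambda>0$, of
\begin{equation}\label{mod}
s\beta_s=X(\beta),\qquad -s\frac{\lambda_s}{\lambda}=b(\beta),\qquad \frac{q_s}{\lambda}=v(\beta),\qquad s\ge1,
\end{equation}
the map
\begin{equation}\label{sol}
u(t,x)=Q\Big(\kappa s,\beta(s),\frac1s\Big)\Big(\frac{x-q(s)}{\lambda(s)}\Big),\qquad t=\int_1^s\lambda^2(s')\,ds',
\end{equation}
is an exact solution to \eqref{SM}. It satisfies $\|\nabla u(t)\|_{L^\infty}\approx1/\lambda$, and its forward lifespan is $T=\int_1^\infty\lambda^2ds\in(0,+\infty]$.
\end{theorem}

When $T<\infty$, the \emph{singular set} of $u$ is the set of points in no neighborhood of which $\nabla u$ stays bounded as $t\to T$.

\begin{corollary}[Singular sets and blow up speeds]\label{sets}
Let $n\ge34$ and $0<\delta<\frac12$. There is a small perturbation $g$ of $g_0$ for which all of the following hold.
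\begin{itemize}
\item[(i)] Let $\widehat K$ be any nonempty compact connected subset of $\R^2\cup\{\infty\}$. There is a solution with data in $\cS$ which blows up in finite time with singular set $\widehat K\cap\R^2$.
\item[(ii)] There is a $C^\infty$ solution on $[0,\infty)\times\R^2$, of bounded energy and with $u(t)\in\cS$ for all $t$, which is nonconstant for $t<T$ and equal to $p$ for $t\ge T$, where $0<T<\infty$.
\item[(iii)] Let $\rho\in C^1((0,1])$ be any positive function with $\frac12+\delta\le r\rho'(r)/\rho(r)\le\frac1\delta$. There is a solution with data in $\cS$ which blows up in finite time with $\|\nabla u(t)\|_{L^\infty}\approx1/\rho(T-t)$.
\end{itemize}
\end{corollary}

Time reversal changes $J$ into $-J$. Applying (ii) to $(N,-J)$, we see that uniqueness can fail for $C^\infty$ solutions of bounded energy, even with constant initial data.

\begin{corollary}[Blow up as a reachability problem]\label{halt}
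Consider a smooth flow on a closed manifold $B_1$, an open set $O\subset B_1$, and $n\ge8\dim B_1+18$. There are a small perturbation $g$ of $g_0$ and a smooth embedding $\beta\mapsto u_\beta$ of $B_1$ into $\cS$ such that the solution with data $u_\beta$ blows up in finite positive time if and only if the forward orbit of $\beta$ meets $O$.
\end{corollary}

Tao \cite{Tao3} constructs a diffeomorphism of a closed manifold and an open set which the orbits of explicit points meet exactly when a universal Turing machine halts on the corresponding inputs. For its suspension, Corollary \ref{halt} turns the halting problem into a question of blow up for one fixed target.

In Theorem \ref{main} the parameter $\beta$ moves more and more slowly in renormalized time. Flows with polynomially growing derivatives can be realized at constant speed.

\begin{theorem}[Compact dynamics and failure of soliton resolution]\label{compact}
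Let $\varphi_t$ be a smooth flow on a closed manifold $B$ of positive dimension, such that each derivative of $\varphi_t$ on $B$ grows at most polynomially in $|t|$. Let $n\ge8\dim B+10$. There are a small perturbation $g$ of $g_0$, a constant $\kappa>0$ and a smooth embedding $Q:\mathbb S^1\times B\to\cS$ such that
\[
u(t)=Q(\theta+\kappa t,\varphi_t\beta),\qquad t\in\R,
\]
solves \eqref{SM} for all $(\theta,\beta)$.

In particular, for $n\ge34$, there are a small perturbation $g$ of $g_0$ and a nonconstant global solution whose orbit is precompact in $\cS$, and whose orbit closure contains no solution which is almost periodic in time, or periodic up to isometries of $\R^2$ and of $N$.
\end{theorem}

Such a solution emits no radiation. Up to scaling and translation, its only nonconstant limit profiles are the points of its orbit closure. Hence (c) fails even along a sequence of times, and even if traveling waves, precessing waves and breathers are all counted as solitons.

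\medskip
The metrics are built for the purpose, and their curvature is not close to that of $g_0$. We prove nothing about generic metrics or about the stability of these solutions. Nor do we settle the large data conjectures for the round sphere and the hyperbolic plane. On the sphere, the conservation of $\int|u-p|^2$ excludes \eqref{sol} with $\lambda\to0$. Our results show that a proof of (a), (b) or (c) has to use special properties of the target such as this one.

The idea of fitting the nonlinearity to a prescribed solution, subject only to the local conservation laws, is taken from Tao. He used it for supercritical Schr\"odinger systems \cite{Tao2} and for the universality of potential wells \cite{Tao3}. Topping \cite{Top} and Engelstein and Mendelson \cite{EM} designed targets for which bubbles of the heat flow and of wave maps wind, and are not unique; those bubbles are harmonic and sit at one point. Solutions of \eqref{SM} generated by a Killing field appear in \cite{SW}. The new difficulties here are that the energy is finite and scale invariant, that the only freedom is a K\"ahler potential, and that the solutions must end in a tail which we cannot prescribe freely.

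\section{Strategy of the proof}

\step{1}{Renormalization.}
We look for one profile $U(m,y)$, where $m$ ranges over a compact manifold containing a fast phase $\theta$, the parameter $\beta$ and a clock $\eta=1/s$. All the solutions \eqref{sol} are obtained from a single equation for $U$.

\step{2}{The outer profile.}
The metric is flat near $p$, so the tail of $U$ must solve the free Schr\"odinger equation. A slowly modulated source of frequency $e^{i\theta}$ radiates very little. In Theorem \ref{main} this radiation is $O(s^{-\infty})$, which beats the polynomial growth in $s$ of the derivatives of \eqref{mod}. It can thus be compensated by an incoming wave which depends smoothly on $m$. In Theorem \ref{compact} we remove it by truncating the source in time frequency.

\step{3}{The conservation laws.}
For a fixed map, the equation is linear in the K\"ahler potential. Its components tangent to the image of $U$ are local conservation laws. The main point is that they can be solved with no constraint on $X,b,v$, once the bubble is made to carry no mass, momentum, angular momentum or virial. Its energy is then the only nonzero conserved quantity, and the energy does not see the scale or the center. The mass is canceled by two rapidly rotating components of opposite frequencies, in the spirit of the Nash twist \cite{Nash}.

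\step{4}{Construction of the metric.}
The image of $U$ is totally real. We use the first two normal derivatives of the potential to realize the solution of the conservation laws, and the third to canc, with a small change of the metric, the remaining components of the equation.

\section{The renormalized equation and the outer profile}

\step{1}{Renormalization.}
Let $\cB$ be a compact manifold, possibly with boundary, and $M=\mathbb S^1\times\cB$. To a vector field $\Xi$ and functions $\fb,\fv$ on $\cB$ we associate the vector field
\begin{equation}\label{T}
\cT=\pa_\theta+\Xi+(\fb\, y-\fv)\cdot\nabla_y\qquad\text{on }M\times\R^2 .
\end{equation}
Suppose that $U:M\times\R^2\to N$ solves
\begin{equation}\label{ren}
\cT U=J\tau(U),
\end{equation}
the tension being taken in $y$. Let $m(\theta)$ be an integral curve of $\pa_\theta+\Xi$, and let
\begin{equation}\label{char}
\lambda_\theta=-\fb\lambda,\qquad q_\theta=\fv\lambda,\qquad t_\theta=\lambda^2 .
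\end{equation}
By the chain rule, $U(m,(x-q)/\lambda)$ solves \eqref{SM}. We need two cases, each depending on a small parameter $\e>0$:
\begin{align*}
\text{(A)}&\quad \cB=B\times[0,1]\ni(\beta,\eta),\quad \Xi=\e^2\eta(X-\eta\pa_\eta),\quad \fb=\e^2\eta b,\quad \fv=\e v;\\
\text{(B)}&\quad \cB=B,\quad \Xi=\e^2X,\quad \fb=0,\quad \fv=0.
\end{align*}
In case (B), $X$ is the generator of the flow in Theorem \ref{compact}. We denote the corresponding vector fields by $\cT_\e$.

\step{2}{The model profile.}
Let $d=2\dim B+2$. By Whitney's theorem there is an embedding $\iota$ of $\cB$ into the open hemisphere $\{|\xi|=1,\ \xi_1>0\}$ of $\R^d$.

Let $K_0$ and $K_1=-K_0'$ be the modified Bessel functions, and $r=|y|$. The function $K_0(r)=\int_0^\infty e^{-r\cosh t}dt$ is log convex. Hence $K_1/K_0$ decreases, and $K_0(\sqrt2r)/K_0(r)^2$ has a positive derivative. We can therefore choose smooth positive radial functions $A_0,A_1,A_2$ on $\R^2$ such that
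\[
(A_0,A_1,A_2)=\big(K_0(r),\,K_1(r)/r,\,K_0(\sqrt2r)\big)\quad\text{for }r\ge1,
\]
and $A_0'<0$, $(A_2/A_0^2)'>0$ for all $r>0$. Set
\[
W=(A_0,\,A_1y_1,\,A_1y_2,\,A_2),\qquad \Omega=\operatorname{diag}(1,1,1,2),\qquad F=(\Omega-\Delta)W .
\]
Then $W$ is a real Schwartz function and $F$ is supported in $|y|\le1$. The model profile is
\[
z_0=e^{i\theta\Omega}W(y)\otimes\iota\ :\ M\times\R^2\to\C^4\otimes\C^d=\C^{4d}.
\]
We call an immersion \emph{totally real} if its differential maps each basis of the tangent space to vectors which are independent over $\C$.

\begin{lemma}\label{model}
The map $z_0$ is an injective, totally real immersion, and its first block of $d$ coordinates has norm $A_0(r)$. There is a smooth radial function $P(y)$, supported in $|y|\le1$, such that
\begin{equation}\label{press}
\Re\langle(i\pa_\theta+\Delta)z_0,dz_0\rangle=dP\qquad\text{on }M\times\R^2 .
\end{equation}
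\end{lemma}

\begin{proof}
The first block is $A_0(r)e^{i\theta}\iota$. It determines $r$, and also $\theta$ and $\iota$ because $\iota_1>0$. The next two blocks then determine $y$.

Since $\iota\cdot d\iota=0$ and $W\neq0$, it is enough to check that $e^{i\theta\Omega}W$ is a totally real immersion of $\mathbb S^1\times\R^2$. The holomorphic map $\zeta\mapsto(\zeta_2/\zeta_1,\zeta_3/\zeta_1,\zeta_4/\zeta_1^2)$ sends it to $(yA_1/A_0,\,A_2/A_0^2)$. This is a real valued immersion of $\R^2$ which does not depend on $\theta$. As $\Omega W\neq0$, the three derivatives are independent over $\C$.

Finally $(i\pa_\theta+\Delta)z_0=-e^{i\theta\Omega}F\otimes\iota$. The $\theta$ component of the left side of \eqref{press} vanishes because $F$ and $W$ are real. The $\cB$ components vanish because $\iota\cdot d\iota=0$. What remains is $-F\cdot dW$. This form on $\R^2$ is $O(2)$ invariant and supported in $|y|\le1$, so it has a radial primitive with the same support.
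\end{proof}

\step{3}{Exact solutions outside the core.}

\begin{proposition}\label{outer}
In cases (A) and (B), for small $\e$, there are $z_\e\in C^\infty(M;\cS(\R^2;\C^{4d}))$ such that
\[
(i\cT_\e+\Delta)z_\e=0\ \text{ for }|y|\ge1,\qquad z_\e\to z_0\ \text{ in }C^\infty(M;\cS)\ \text{ as }\e\to0 .
\]
\end{proposition}

\begin{proof}
We write $z_\e=e^{i\theta\Omega}Z$, with $Z$ independent of $\theta$.

\emph{Case (A).} Put
\[
L=\Omega-\Delta+i\e v(\beta)\cdot\nabla,\qquad D=\eta\,(X-\eta\pa_\eta+b\,y\cdot\nabla).
\]
Then $(i\cT_\e+\Delta)z_\e=-e^{i\theta\Omega}(L-i\e^2D)Z$, and it suffices to solve
\begin{equation}\label{eqZ}
(L-i\e^2D)Z=F\otimes\iota .
\end{equation}
For small $\e$ the symbol of $L$ is at least $(1+|\xi|^2)/2$. So $L^{-1}$ acts on $\mathcal X=C^\infty(\cB;\cS)$, uniformly in $\e$, and it commutes with multiplication by $\eta$. Also $D$ maps $\eta^j\mathcal X$ to $\eta^{j+1}\mathcal X$. Hence
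\[
Z_j=\sum_{l<j}(i\e^2L^{-1}D)^lL^{-1}(F\otimes\iota)
\]
satisfies $(L-i\e^2D)Z_j=F\otimes\iota-G_j$, where $G_j=(\e^2\eta)^jF_j$ and $F_j$ is bounded in $\mathcal X$ uniformly in $\e$.

We remove $G_j$ by integrating from the future. Given $(\beta,\eta)$ with $\eta>0$, let $\mathfrak m(\theta)$, $\theta\ge0$, be its orbit under $\Xi$. Solve \eqref{char} along it with $(\lambda,q,t)=(1,0,0)$ at $\theta=0$, and define
\begin{equation}\label{duh}
Y_j(\beta,\eta)=-i\int_0^\infty e^{i\theta\Omega}e^{-it(\theta)\Delta}\Big[G_j\Big(\mathfrak m(\theta),\frac{\,\cdot-q(\theta)}{\lambda(\theta)}\Big)\Big]d\theta .
\end{equation}
This is Duhamel's formula for $i\pa_t+\Delta$ in the renormalized variables. It gives $(L-i\e^2D)Y_j=G_j$, provided that the integral converges with its derivatives.

To check the convergence, parametrize the orbit as $\mathfrak m=(\varphi_\sigma\beta,\eta e^{-\sigma})$, where $\varphi_\sigma$ is the flow of $X$. Then
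\[
\theta=\frac{e^\sigma-1}{\e^2\eta},\qquad \lambda=\exp\Big(-\int_0^\sigma b(\varphi_{\sigma'}\beta)\,d\sigma'\Big),
\]
\[
q=\frac1{\e\eta}\int_0^\sigma e^{\sigma'}\lambda v\,d\sigma',\qquad t=\frac1{\e^2\eta}\int_0^\sigma e^{\sigma'}\lambda^2d\sigma' .
\]
Let $\varrho=\e^2\eta e^{-\sigma}$. The derivatives of order at most $k$ of $\varphi_\sigma$ are $O(e^{C_k\sigma})$. Thus, at fixed $\sigma$, the derivatives of order at most $k$ in $(\beta,\eta)$ of $\mathfrak m,\theta,\theta_\sigma,\lambda^{\pm1},q,t$ are $O(\varrho^{-C_k})$. Translations, dilations and $e^{it\Delta}$ act on $\cS$ with bounds which are polynomial in their parameters. On the other hand $G_j(\mathfrak m)=\varrho^jF_j(\mathfrak m)$.

Consequently, for any Schwartz seminorm $\|\cdot\|$ and any $k$, there is an exponent $C$ independent of $j$ such that, for $j>C$ and $|\alpha|\le k$,
\begin{equation}\label{flat}
\|\pa_{\beta,\eta}^\alpha Y_j\|\lesssim_j\int_0^\infty\varrho^{j-C}d\sigma\lesssim(\e^2\eta)^{j-C}.
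\end{equation}
So for large $j$ the function $Z_j+Y_j$ solves \eqref{eqZ}, and its regularity and decay, up to $\eta=0$, are as high as we wish.

It remains to see that this solution does not depend on $j$. The difference $V$ of the solutions for $j$ and $j+1$ solves the homogeneous equation, and $\|V\|_{L^2}=O(\eta^{j-C})$. Conservation of the $L^2$ norm for the free equation gives
\[
\|V(\beta,\eta)\|_{L^2}=\lambda\,\|V(\varphi_\sigma\beta,\eta e^{-\sigma})\|_{L^2}\lesssim e^{(\|b\|_\infty+C-j)\sigma}.
\]
Letting $\sigma\to\infty$, we get $V=0$ for large $j$. The common value $Z$ therefore lies in $\mathcal X$. By \eqref{flat}, it tends in $\mathcal X$ to $(\Omega-\Delta)^{-1}F\otimes\iota=W\otimes\iota$ as $\e\to0$.

\emph{Case (B).} Choose a Schwartz function $k$ on $\R$ with $\hat k\in C_c^\infty(-\frac12,\frac12)$ and $\hat k(0)=1$. Define
\[
G(s)=\frac1{2\pi}\int e^{is\xi}\,\hat k(\xi)\,(\Omega-\xi-\Delta)^{-1}F\,d\xi,\qquad
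Z=\int_\R G(s)\otimes(\iota\circ\varphi_{\e^2s})\,ds .
\]
Then $G\in\cS(\R\times\R^2)$, $\int G\,ds=W$ and $(\Omega-\Delta+i\pa_s)G=k(s)F$. By the growth assumption on $\varphi_t$ and dominated convergence, $Z$ lies in $C^\infty(B;\cS)$ and tends to $W\otimes\iota$ in this space. An integration by parts in $s$ gives
\[
(\Omega-\Delta-i\e^2X)Z=F\otimes\int k(s)\,\iota\circ\varphi_{\e^2s}\,ds,
\]
which vanishes for $|y|\ge1$.
\end{proof}

\section{Construction of the metric}

For a real function $\Phi$ on $\C^n$, write $\pa\bar\pa\Phi$ and $\pa^2\bar\pa\Phi$ for the multilinear forms with coefficients $\pa_{z}\pa_{\bar z}\Phi$ and $\pa_z\pa_z\pa_{\bar z}\Phi$. Set
\[
g_\Phi(\xi,\xi')=\Re\,\pa\bar\pa\Phi(\xi,\bar\xi'),\qquad \alpha_\Phi=\tfrac12\Im\pa\Phi .
\]
Then $d\alpha_\Phi(\xi,\xi')=g_\Phi(i\xi,\xi')$. In terms of real derivatives,
\begin{equation}\label{real}
\alpha_\Phi(\xi)=-\tfrac14d\Phi(i\xi),\qquad g_\Phi(\xi,\xi)=\tfrac14\big(D^2\Phi(\xi,\xi)+D^2\Phi(i\xi,i\xi)\big).
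\end{equation}

\begin{proposition}\label{fill}
Let $\cT_\e$ and $z_\e$ be as in Proposition \ref{outer}, and $n\ge4d+2$. There is $R>0$ such that, for every $\delta>0$ and all sufficiently small $\e$, one can find
\begin{itemize}
\item $\psi\in C_c^\infty(\{|z|<R\})$ with $\|\psi\|_{C^{2,\gamma}}<\delta$,
\item $w\in C^\infty(M\times\R^2;\C^2)$ supported in $|y|\le2$,
\end{itemize}
such that $U=(z_\e,0,w)$ takes its values in $\{|z|<R\}\subset\C^n$ and solves \eqref{ren} for the metric with potential $|z|^2+\psi$.
\end{proposition}

The rest of this section is the proof. We regard $z_\e$ as a map to $\C^{n-2}$ by adding zeros. The symbol $o(1)$ denotes a quantity which tends to zero with $\e$ in $C^\infty(M;\cS)$, or in $C^\infty(M)$. We write $\mathbb D=\{|y|\le2\}$. The indices $j,k$ refer to $y_1,y_2$ and are summed when repeated.

\step{1}{The equation as a linear condition on the potential.}
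For the metric $g_\Phi$, equation \eqref{ren} says that the covector $\cE_\Phi=g_\Phi(\tau(U)+i\cT U,\cdot)$ along $U$ vanishes. In coordinates,
\begin{equation}\label{res}
\cE_\Phi(\xi)=\Re\Big[\pa\bar\pa\Phi\big(i\cT U+\Delta U,\bar\xi\big)+\pa^2\bar\pa\Phi\big(\pa_kU,\pa_kU,\bar\xi\big)\Big],
\end{equation}
which is linear in $\Phi$.

Let $a=U^*\alpha_\Phi$ and $h=U^*g_\Phi$. The pullback $U^*\cE_\Phi$ is the $1$-form $\cL(a,h)$ on $M\times\R^2$ given by
\begin{equation}\label{L}
\cL(a,h)(Z)=\pa_k\big(h(\pa_k,Z)\big)-\tfrac12Z(h_{kk})+da(\cT,Z),
\end{equation}
whenever $Z$ is one of the $\pa_j$ or a vector field on $M$. Indeed $\nabla_k(ZU)=\nabla_Z\pa_kU$ for such $Z$. Note that the components of $h$ with both indices along $M$ do not appear in \eqref{L}.

Let $\fc$ be the Lie algebra spanned by $\pa_1$, $\pa_2$, $y_1\pa_2-y_2\pa_1$ and $y\cdot\nabla$. The \emph{moments} of a $1$-form $a$ are the functions $\int a(Z)\,dy$ on $M$, where $Z\in\fc$ or $Z$ is a vector field on $M$.

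\begin{lemma}\label{mom}
Let $a,h$ be smooth and rapidly decreasing in $y$, and assume that all the moments of $a$ vanish. Then, for $Y\in\fc$ and any vector field $Z$ on $M$,
\[
\int\cL(a,h)(Y)\,dy=0,\qquad \int\cL(a,h)(Z)\,dy=-Z\Big(\frac12\int h_{kk}\,dy\Big).
\]
\end{lemma}

\begin{proof}
The terms in $h$ give the right sides after an integration by parts, since the elements of $\fc$ are conformal Killing fields. For $V=Y$ or $V=Z$, we have
\[
da(\cT,V)=\cT\big(a(V)\big)-V\big(a(\cT)\big)-a([\cT,V]).
\]
Each of $V$, $\cT$ and $[\cT,V]$ is the sum of a vector field on $M$ and an element of $\fc$ with coefficients in $C^\infty(M)$. So $a(V)$, $a(\cT)$ and $a([\cT,V])$ have zero mean in $y$. Such vector fields also preserve the functions of zero mean, because the divergence of an element of $\fc$ is constant. Hence $\int da(\cT,V)\,dy=0$.
\end{proof}

\step{2}{Cancellation of the mass.}
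Take a radial cutoff $\chi$, equal to $1$ for $|y|\le1$ and supported in $\mathbb D$. With $P$ from Lemma \ref{model} and $\Lambda=\lceil1/\e\rceil$, set
\[
R_\pm=\chi\pm\tfrac12P,\qquad w=\Lambda^{-1/2}\big(R_+e^{i\Lambda\theta},\,R_-e^{-i\Lambda\theta}\big),\qquad U=(z_\e,w).
\]
Let $\alpha_{\rm e},g_{\rm e}$ be the Euclidean forms. Since $R_+^2-R_-^2=2P$,
\[
w^*\alpha_{\rm e}=P\,d\theta,\qquad w^*g_{\rm e}=\Lambda^{-1}(dR_+^2+dR_-^2)+\Lambda(R_+^2+R_-^2)\,d\theta^2 .
\]
Put $a=U^*\alpha_{\rm e}$. Let $h$ be $U^*g_{\rm e}$ with the last term above removed, which does not affect \eqref{L}. Then
\[
a=a_0+o(1),\qquad h=h_0+o(1),
\]
where $h_0=z_0^*g_{\rm e}$, $a_0=\mu(y)\,d\theta$ and $\mu=\frac12\Omega W\cdot W+P$.

Let $\cL_0$ be the operator \eqref{L} for $\cT=\pa_\theta$. We have $\cL_0(P\,d\theta,0)=-dP$, so \eqref{press} gives $\cL_0(a_0,h_0)=0$. Testing this identity against $y\cdot\nabla$ yields $\int\mu\,dy=0$. Thus all the moments of $a_0$ vanish. Moreover $E_0=\frac12\int (h_0)_{kk}\,dy$ is constant on $M$.

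We conclude that $\cL(a,h)$, the moments of $a$, and $\frac12\int h_{kk}\,dy-E_0$ are all $o(1)$. In addition $\cL(a,h)$ is supported in $\mathbb D$, because $U$ solves the free equation outside $\mathbb D$.

\step{3}{Solution of the conservation laws.}
We claim that there are a $1$-form $a'$ and a symmetric tensor $h'$, both $o(1)$ and supported in $M\times\mathbb D$, such that
\begin{equation}\label{cons}
\cL(a+a',h+h')=0 .
\end{equation}
We use Bogovskii's operator $\mathfrak B$ \cite{Bog}. It is linear, it maps smooth functions supported in $\mathbb D$ to smooth vector fields supported in $\mathbb D$ continuously for the $C^\infty$ topology, and $\operatorname{div}\mathfrak Bf=f$ when $\int f=0$. It acts in $y$, with $m$ as a parameter. Fix $\chi_0\in C_c^\infty(\mathbb D)$ with $\int\chi_0=1$. We make four successive corrections, each $o(1)$ and supported in $\mathbb D$, and keep the names $a,h$ for the corrected objects.

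\emph{The moments.} Choose a basis $Y_1,\dots,Y_4$ of $\fc$, and $1$-forms $\vartheta_1,\dots,\vartheta_4$ on $\R^2$, supported in $\mathbb D$, with $\int\vartheta_l(Y_{l'})\,dy=\delta_{ll'}$. Subtract from $a$ the form
\[
\chi_0\int a|_{TM}\,dy+\sum_l\vartheta_l\int a(Y_l)\,dy .
\]
All the moments now vanish.

\emph{The momentum equations.} By Lemma \ref{mom}, the vector field $f_j=\cL(a,h)(\pa_j)$ is orthogonal to $\fc$. Let $\Pi_{kj}=-(\mathfrak Bf_j)_k$. Then $\pa_k\Pi_{kj}=-f_j$ and $\int\Pi_{kj}=\int y_kf_j$. It follows that $\Pi_{12}-\Pi_{21}$ and $\Pi_{kk}$ have zero mean. Put
\[
\zeta=\mathfrak B(\Pi_{12}-\Pi_{21}),\qquad S_{1j}=\Pi_{1j}-\pa_2\zeta_j,\qquad S_{2j}=\Pi_{2j}+\pa_1\zeta_j .
\]
The tensor $S$ is symmetric, $\pa_kS_{kj}=-f_j$ and $\int S_{kk}=0$. Add $S_{kj}\,dy_kdy_j$ to $h$, and add $-\frac12S_{kk}\,d\theta$ to $a$. The moments still vanish. Since $d\theta(\cT)=1$, the component $\cL(\pa_j)$ changes by
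\[
\pa_kS_{kj}-\tfrac12\pa_jS_{kk}+\tfrac12\pa_jS_{kk}=-f_j ,
\]
and it is now zero.

\emph{The energy.} Add $\big(E_0-\frac12\int h_{kk}\,dy\big)\chi_0\,(dy_1^2+dy_2^2)$ to $h$. A tensor which is conformal in $y$ does not contribute to $\cL(\pa_j)$. After this correction $\frac12\int h_{kk}\,dy=E_0$ on $M$.

\emph{The remaining equations.} By Lemma \ref{mom}, $\cL(a,h)(Z)$ now has zero mean for every $Z\in TM$. Add $-\big(\mathfrak B[\cL(a,h)(Z)]\big)_k$ to the mixed components $h(\pa_k,Z)$. This cancels $\cL(Z)$ and does not change $\cL(\pa_j)$. The claim \eqref{cons} is proved.

\step{4}{The first two normal derivatives of the potential.}
By Lemma \ref{model} and Proposition \ref{outer}, $z_\e$ is a totally real embedding of $M\times\{|y|\le3\}$ for small $\e$. Call its image $\Sigma$. In case (A), first extend $z_\e,a',h'$ slightly beyond $\eta=0$ and $\eta=1$ by a continuous linear extension operator \cite{See}, and cut off the extensions of $a',h'$. The embeddings converge in $C^\infty$, so they have tubular neighborhoods of a fixed radius. We write their points as $z_\e(m,y)+\nu$, with $\nu$ Euclidean normal to $\Sigma$.

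Total reality means that $\xi\mapsto(i\xi)^\perp$ is injective from $T\Sigma$ to the normal bundle. Hence there is a function $\psi_1$, linear in $\nu$, with
\[
-\tfrac14d\psi_1(i\xi)=a'(\xi)\quad\text{for }\xi\in T\Sigma .
\]
There is then a function $\psi_2$, quadratic in $\nu$, with
\[
\tfrac14D^2\psi_2(i\xi,i\xi)=h'(\xi,\xi)-g_{\psi_1}(\xi,\xi)\quad\text{for }\xi\in T\Sigma .
\]
We make these choices unique by composing with the orthogonal projection onto $(iT\Sigma)^\perp:=\{(i\xi)^\perp:\xi\in T\Sigma\}$. Along $\Sigma$, the differential of $\psi_2$ vanishes, and so does $D^2\psi_2(\xi,\cdot)$ for tangent $\xi$. Thus \eqref{real} shows that $\psi_1+\psi_2$ induces exactly $(a',h')$ on $\Sigma$.

Multiply $\psi_1+\psi_2$ by a fixed cutoff in $\nu$, and by a fixed cutoff in the last two coordinates of $\C^n$ which equals $1$ near the range of $w$. The result $\psi'$ is supported in a fixed ball and tends to zero in $C^\infty$. Its support lies over $|y|\le2$. The first block of $z_0$ has norm $A_0(r)$, and $A_0(3)<A_0(2)$. So if the radius of the tube is small, the support of $\psi'$ does not meet $U(\{|y|\ge3\})$.

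Let $\Phi'=|z|^2+\psi'$. By \eqref{cons}, the covector $\cE=\cE_{\Phi'}$ annihilates the tangent spaces of the image of $U$. It vanishes for $|y|\ge2$. We now fix $\e$ so small that $\|\psi'\|_{C^{2,\gamma}}<\delta/2$.

\step{5}{The third normal derivative.}
The map $U$ is a totally real embedding of $M\times\{|y|\le3\}$, since its projection $z_\e$ is one. Call its image $\Sigma'$. As before we extend it across the boundary of $M$, and we extend $\cE$ as a conormal field. By total reality there is a smooth conormal field $\ell$ along $\Sigma'$ with
\[
\ell(i\pa_1U)=1,\qquad \ell(i\pa_2U)=0 .
\]
Put $\ell'=4\cE-\frac83\cE(i\pa_1U)\,\ell$. In a tubular neighborhood of $\Sigma'$, define
\[
\psi''(U+\nu)=\chi(|\nu|/r_0)\,\ell(\nu)^2\,\ell'(\nu),
\]
where $r_0>0$ is small. This function vanishes to third order on $\Sigma'$, and there $D^3\psi''$ vanishes as soon as one of its arguments is tangent. Inserting this in \eqref{res}, we obtain
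\begin{align*}
\cE_{\psi''}(\xi)&=\tfrac18\Re D^3\psi''\big(\pa_kU-\mathbf i\,i\pa_kU,\ \pa_kU-\mathbf i\,i\pa_kU,\ \xi+\mathbf i\,i\xi\big)\\
&=-\tfrac18D^3\psi''(i\pa_kU,i\pa_kU,\xi)
=-\tfrac18\big(2\ell'(\xi)+4\ell'(i\pa_1U)\,\ell(\xi)\big)=-\cE(\xi),
\end{align*}
where $\mathbf i$ denotes the imaginary unit of the complexified tangent space.

For small $r_0$ the support of $\psi''$ does not meet $U(\{|y|\ge3\})$. Hence $\cE_{\Phi'+\psi''}=0$ on all of $M\times\R^2$. Finally $\|\psi''\|_{C^2}=O(r_0)$ and $\|\psi''\|_{C^3}=O(1)$, so that $\|\psi''\|_{C^{2,\gamma}}=O(r_0^{1-\gamma})$. For small $r_0$, the function $\psi=\psi'+\psi''$ has the required properties. This proves Proposition \ref{fill}. \qed

\section{Proof of the main results}

\step{1}{Transfer to $N$.}
Choose holomorphic coordinates at $p$ in which $g_0$ has a potential $|z|^2+\Psi$ with $\Psi=O(|z|^3)$. Replace $\Psi$ by $(1-\chi(|z|/r))\Psi$. This changes the metric by $O(r^{1-\gamma})$ in $C^\gamma$, and makes it Euclidean on $|z|\le r$. Fix $r$ small.

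The condition $n\ge8\dim B+10$ is $n\ge4d+2$. Apply Proposition \ref{fill} with $\delta$ small depending on $r$, and add $(r/R)^2\psi(Rz/r)$ to the potential. We obtain a small perturbation $g$ of $g_0$. Equation \eqref{ren} is unchanged when the metric is multiplied by a constant, so $(r/R)U$ solves it for $g$. Set
\[
Q(m)(y)=\frac rR\,U\Big(m,\frac y\e\Big),\qquad \kappa=\e^{-2}.
\]
The map $Q:M\to\cS$ is a smooth embedding, since $m\mapsto U(m,0)$ is one.

\step{2}{Proof of Theorem \ref{main}.}
We use case (A). Let $(\beta,\lambda,q)$ solve \eqref{mod}, and put $\theta=s/\e^2$, $\eta=1/s$. Then $(\theta,\beta,\eta)$ is an integral curve of $\pa_\theta+\Xi$, and $(\e\lambda,q,t)$ solves \eqref{char}. Hence \eqref{sol} solves \eqref{SM}.

The family $Q(M)$ is compact and consists of immersions, which gives $\|\nabla u\|_{L^\infty}\approx1/\lambda$. Suppose that $T=\int_1^\infty\lambda^2ds$ is finite. Since $s\lambda_s/\lambda$ is bounded, we then have $s\lambda^2\to0$, and $\nabla u$ blows up at $T$. By uniqueness \cite{DW,McG}, $T$ is the lifespan. \qed

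\step{3}{Proof of Corollary \ref{sets}.}
Take a diffeomorphism of a closed surface with six disjoint compact sets $H_1,\dots,H_6$ such that every sequence of six symbols is the forward itinerary of some point. The third iterate of Smale's horseshoe is an example. Let $(B,X)$ be its suspension with return time $1$, so that $\dim B=3$. Let $\phi\ge0$ be a bump function on $(0,1)$ with integral $1$. Choose smooth $b,v$ such that, on the orbit segments issued from $H_l$,
\[
b=1+\phi\,b_l,\qquad v=\phi\,v_l .
\]
Here $(b_l,v_l)$ runs over $(0,\pm e_1)$, $(0,\pm e_2)$ and $(\pm L,0)$, with $L=2+\delta^{-2}$. Apply Theorem \ref{main}. In the time $\sigma=\log s$,
\[
\frac{d\beta}{d\sigma}=X,\qquad \frac{d\log(s\lambda)}{d\sigma}=1-b,\qquad \frac{dq}{d\sigma}=s\lambda\,v .
\]
During each unit interval of $\sigma$, we may therefore choose freely one of the following moves: translate $q$ by a step of length $s\lambda$ parallel to an axis, or multiply the step length $s\lambda$ by $e^{\pm L}$. Every infinite sequence of moves is realized by some $\beta(1)\in B$.

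\emph{Proof of (i).} Let $O_j$ be the $1/j$ neighborhood of $\widehat K$ for the spherical distance, with $\infty$ removed. It is a connected open subset of $\R^2$. Start with $q\in O_1$. At stage $j$, the point $q$ lies in $O_j$. Choose a path in $O_j$ which starts at $q$, passes within spherical distance $1/j$ of every point of $\widehat K$, and ends in $O_{j+1}$. Decrease the step length until a sequence of steps can follow this path with the same properties, $1/j$ being replaced by $2/j$. Perform these steps and go to the next stage.

The set of limit points of $q(s)$ in $\R^2\cup\{\infty\}$ is then $\widehat K$. Since $s\lambda$ never increases, $\lambda\lesssim1/s$ and $T<\infty$. By \eqref{sol}, $|\nabla u|\approx1/\lambda$ at the point $q(s)$, so every point of $\widehat K\cap\R^2$ is singular. On a compact set disjoint from $\widehat K$, the Schwartz bounds on $Q$ show that $u(t)\to p$ with all its space derivatives. This proves (i).

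\emph{Proof of (ii).} Take $\widehat K=\{\infty\}$. Then $u(t)\to p$ in $C^\infty_{\rm loc}(\R^2)$ as $t\to T$. By the equation, all time derivatives tend to zero locally as well. The extension by $p$ for $t\ge T$ is the required solution.

\emph{Proof of (iii).} Define $r=r(s)$ by $s=1+\int_r^1\rho^{-2}$. The lower bound on $r\rho'/\rho$ gives $\rho^2/r\to0$ as $r\to0$, and $\int_r^1\rho^{-2}\le r/(2\delta\rho(r)^2)$. Thus $r(s)$ is defined for all $s\geq1$, it tends to $0$, and for large $s$
\[
0\le-\frac{d\log\rho(r(s))}{d\sigma}=\frac{r\rho'}{\rho}\cdot\frac{s\rho^2}{r}\le\frac1{\delta^2}.
\]
The two moves which do not translate change $\log\lambda$ by $-1\pm L$. Choosing at each step the one which acts against the sign of $\log\lambda-\log\rho(r(s))$, we keep $\lambda(s)\approx\rho(r(s))$. Hence
\[
T-t=\int_s^\infty\lambda^2\approx\int_s^\infty\rho(r(s'))^2ds'=r(s).
\]
The upper bound on $r\rho'/\rho$ then gives $\lambda\approx\rho(T-t)$. \qed

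\step{4}{Proof of Corollary \ref{halt}.}
Choose a smooth function $f\ge0$ on $B_1$ with $\{f>0\}=O$. Let $X_1$ be the generator of the given flow. On $B=B_1\times\mathbb S^1\ni(\beta,\zeta)$, take
\[
X=X_1+\big(\sin\zeta+f(\beta)(1+\cos\zeta)\big)\pa_\zeta,\qquad b=\tfrac12(1-\cos\zeta),\qquad v=0 .
\]
Apply Theorem \ref{main} and set $u_\beta=Q(\kappa,(\beta,0),1)$. If the forward orbit of $\beta$ avoids $O$, then $\zeta\equiv0$, $\lambda\equiv1$ and $T=\infty$. If it meets $O$, then $\zeta$ enters $(0,\pi)$ and increases to $\pi$. In that case $b\to1$, so $\lambda\lesssim s^{-3/4}$ and $T<\infty$. \qed

\step{5}{Proof of Theorem \ref{compact}.}
We use case (B) in step 1. The formula for $u$ follows from \eqref{char} with $\lambda=\e$ and $q=0$.

For the last statement, let $\varphi_t$ be the horocycle flow on $B=\Gamma\backslash PSL(2,\R)$, where $\Gamma$ is a cocompact lattice. It acts on left invariant vector fields by the adjoint action of a unipotent matrix, so its derivatives grow polynomially. It is minimal and mixing; see \cite{BM}.

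Every solution $Q(\theta+\kappa t,\varphi_t\beta)$ has its orbit closure in the compact invariant set $Q(M)$. Suppose that one of these solutions were almost periodic for the uniform distance. Since $Q$ is a homeomorphism onto its image, $t\mapsto\varphi_t\beta$ would be almost periodic. The flow would then be equicontinuous on the closure of this orbit, which is $B$ by minimality. This contradicts mixing.

Finally, suppose that one of these solutions satisfied $u(t+t_0)=I\circ u(t)\circ A$ for all $t$, with $t_0\ne0$ and with isometries $I$ of $N$ and $A$ of $\R^2$. As $Q(M)$ is compact in $\cS$ and contains no constant map, the powers of $A$ are bounded. So $(I,A)$ generates a relatively compact group of isometries, and $u$ is almost periodic. We have just excluded this. \qed

\end{document}
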